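\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathrsfs,booktabs}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\T}{\mathbb T}
\newcommand{\ddc}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lv}{\mathscr L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Rea}{Re}

\title[Hyperbolicity at One Point]{Hyperbolicity at One Point:\\
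Canonical Ampleness and Logarithmic General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact complex manifold, not assumed K\"ahler, and let $D$ be a reduced divisor, possibly zero, whose complement satisfies a uniform disc condition. If the Kobayashi--Royden metric of $X\setminus D$ is nondegenerate at a single point, then $K_X+D$ is big, and it is ample when $D=0$. The disc condition holds on taut manifolds, on Stein manifolds, and on compact manifolds of nonpositive Chern holomorphic sectional curvature. For projective $X$ it can be dropped if the nondegeneracy is uniform near the point. Hence all subvarieties of a Kobayashi hyperbolic quasi-projective variety are of logarithmic general type. Both results come from a sharp inequality for holomorphic discs, proved without area bounds or extremal discs.
\end{abstract}
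\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A compact complex manifold is Brody hyperbolic if it carries no nonconstant entire curve. Kobayashi's conjecture that such a manifold has ample canonical bundle is now a theorem. The K\"ahler case is due to OpenAI \cite[Theorem~1.1]{OpenAI}. Qin and Tian \cite[Theorem~A]{QT1} replaced the K\"ahler form by a strictly positive plurinegative current with smooth exterior derivative whose Lelong upper level sets have dimension at most two. This auxiliary current was then removed by Qin and Tian \cite[Theorem~A]{QT2} and by Li, Sun, Wang and Zhou \cite[Theorem~9.4]{LSWZ}.

By \cite{Brody}, the hypothesis of these theorems is a derivative bound for the holomorphic discs through \emph{every} point. We ask what a bound at one point implies, and we allow a boundary divisor.

\subsection{Canonical positivity from one hyperbolic point}
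Let $M$ be a complex manifold and $\D$ the unit disc. Call $x\in M$ a \emph{hyperbolic point} if
\[
 \{f'(0): f\colon\D\to M\text{ holomorphic},\ f(0)=x\}
\]
is bounded in $T_xM$. We say that $M$ is \emph{hyperbolic near $x$} if the bound is uniform for centers in a neighborhood of $x$.

Zhang \cite{Zhang} showed that a compact K\"ahler manifold with nef canonical bundle and a hyperbolic point is of general type. Qin and Tian \cite{QT2} obtained general type for pseudo-Kobayashi hyperbolic projective varieties and for compact hyperbolic complex spaces. We assume neither a K\"ahler metric nor nefness. In their place we use a convexity property, which is a form of Shiffman's disc condition \cite{Shiffman} made uniform in the radius.

\begin{definition}
A complex manifold $M$ satisfies $\mathrm{(U)}$ if, for every compact $\mathcal K\subset TM$ and every $r\ge1$, there is a compact $\mathcal K'\subset TM$ such that
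\begin{equation}\label{eq:U}
 f'(z)\in\mathcal K\ \text{ for all }|z|\ge R-1
 \quad\Longrightarrow\quad
 f'(z)\in\mathcal K'\ \text{ for all }|z|\ge R-r
\end{equation}
for every $R>1$ and every holomorphic map $f\colon\{|z|<R\}\to M$.
\end{definition}

This condition involves no metric and does not exclude entire curves. For instance, $\C^n$ and all complex tori satisfy it.

\begin{maintheorem}\label{thm:A}
Let $X$ be a compact complex manifold and let $D$ be a reduced divisor on $X$, possibly zero. Suppose that $X\setminus D$ satisfies $\mathrm{(U)}$ and has a hyperbolic point. Then $K_X+D$ is big; in particular, $X$ is Moishezon. If $D=0$, then $X$ is projective and $K_X$ is ample.
\end{maintheorem}

\begin{maincorollary}\label{cor:1}
Let $X$ be a compact complex manifold and $D$ a reduced divisor.
\begin{enumerate}
\item If $X\setminus D$ is taut, for example complete hyperbolic or hyperbolically embedded in $X$, then $K_X+D$ is big.
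\item If $X\setminus D$ is Stein and has a hyperbolic point, then $K_X+D$ is big.
\item If $X$ has a hyperbolic point and a Hermitian metric of nonpositive Chern holomorphic sectional curvature, then $K_X$ is ample.
\end{enumerate}
\end{maincorollary}

A compact Brody-hyperbolic manifold is taut, so Theorem~\ref{thm:A} contains the ampleness theorems quoted above, none of which is used in its proof. Its hypotheses are strictly weaker even when $D=0$. A smooth subvariety of general type of an abelian variety has nonpositive curvature and has hyperbolic points \cite{Yamanoi}, but it may contain elliptic curves.

\subsection{Quasi-projective manifolds}
Condition $\mathrm{(U)}$ excludes rational curves. In the algebraic case we can do without it.

\begin{maintheorem}\label{thm:B}
Let $X$ be a projective manifold and $D$ a reduced divisor. If $X\setminus D$ is hyperbolic near some point, then $K_X+D$ is big.
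\end{maintheorem}

A quasi-projective variety is of \emph{logarithmic general type} if it has a resolution $X\setminus D$ with $X$ projective, $D$ a simple normal crossings divisor, and $K_X+D$ big.

\begin{maincorollary}\label{cor:2}
Let $Y$ be a quasi-projective variety that is Kobayashi hyperbolic modulo a closed subset $Z$. Every irreducible closed subvariety of $Y$ of positive dimension that is not contained in $Z$ is of logarithmic general type.
\end{maincorollary}

For projective $Y$ and $Z=\varnothing$ this is one direction of Lang's conjecture \cite[Conjecture~5.6]{Lang}, proved in \cite{QT2}. The new case of Theorem~\ref{thm:B} is $D\ne0$.

The statement one would most like is Theorem~\ref{thm:A} without $\mathrm{(U)}$, with bigness as the conclusion. We do not prove this for nonalgebraic $X$, and we know no counterexample. Nor does Corollary~\ref{cor:1}(3) settle the quasi-negative conjecture \cite[Conjecture~1.1(b)]{YZ}, whose K\"ahler case is in \cite{Wan}: we do not know that a point of negative curvature is a hyperbolic point.

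\subsection{A sharp disc inequality}
Write $s_\beta$ for the Chern scalar curvature of a Hermitian metric $\beta$. Let $P_\beta(f)$ be the Green integral of its first Chern--Ricci form over a closed disc $f$, defined in \eqref{eq:P}.

\begin{maintheorem}\label{thm:C}
Let $M$ be an $n$-fold satisfying $\mathrm{(U)}$. Let $\eta$ be a Hermitian inner product on $T_xM$ with $|f'(0)|_\eta\le1$ for all holomorphic discs centered at $x$. Let $\beta$ be a Hermitian metric with $s_\beta\ge-n$. Suppose that $M$ has a smooth exhaustion function $\tau\ge0$ with $|\partial\tau|_\beta$ and $\Delta_\beta\tau$ bounded, which is automatic if $M$ is compact. Then
\[
 P_\beta(f)\le\log\frac{\beta^n}{(n+1)^n\eta^n}(x)
\]
for every closed disc $f$ centered at $x$. In particular, $\beta^n\ge(n+1)^n\eta^n$ at $x$.
\end{maintheorem}

The volume bound is an equality for the K\"ahler--Einstein metric at the center of the ball. For compact hyperbolic manifolds the same constant appears in \cite{QT2}; see also \cite{Zhang}.

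\subsection{Outline of the proofs}
\subsubsection*{The disc inequality, Theorem~\ref{thm:C}}
We take from \cite{OpenAI} the idea of varying a disc along a boundary-unitary frame (see also \cite{BR}). The determinant of the frame at the center is governed by $P_\beta$, while hyperbolicity bounds the derivative there. In \cite{OpenAI,QT1,QT2,LSWZ} this is done at an extremal disc, which is obtained by penalizing an area or an energy.

We instead consider all discs whose boundary is uniformly $\eps$-close to that of a given disc. Under $\mathrm{(U)}$, the number $\eps$ can be chosen independently of the given disc so that these discs stay in coordinate charts along a fixed collar (Lemma~\ref{lem:collar}). The two-constants argument used for this goes back to Lehto and Virtanen \cite{LV}. The discs then admit variations of uniform size (Lemma~\ref{lem:tubes}), and a maximizing sequence is enough.

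\subsubsection*{Bigness, Theorems~\ref{thm:A} and~\ref{thm:B}}
We test the inequality against Gauduchon metrics and apply the Hahn--Banach theorem, as in \cite{Lamari,QT2,LSWZ}. Small linear discs turn the bound at $x$ into an averaged bound near $x$, and this is why one point suffices. For Theorem~\ref{thm:B} we lift discs to the affine cone. A local variant of the Green energy of \cite{LSWZ} keeps them away from the vertex.

\begin{table}[ht]
\centering\small
\caption{The main results.}
\begin{tabular}{@{}llll@{}}
\toprule
Result & Setting & Conclusion & Proof\\
\midrule
Thm.~\ref{thm:A} & $\mathrm{(U)}$, one hyperbolic point & $K_X+D$ big; ample if $D=0$ & \S\ref{sec:A}\\
Thm.~\ref{thm:B} & Projective, hyperbolic near a point & $K_X+D$ big & \S\ref{sec:B}\\
Thm.~\ref{thm:C} & $\mathrm{(U)}$, one hyperbolic point & Sharp disc inequality & \S\ref{sec:disc}\\
\bottomrule
\end{tabular}
\end{table}

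\section{Notation and preliminaries}
\subsection{Metrics and closed discs}
Manifolds are connected and have dimension $n\ge1$, and $TM=T^{1,0}M$. We write $\T=\partial\D$, $\langle u\rangle$ for the mean of $u$ over $\T$, $dS$ for planar measure, and $B_r$ for the ball of radius $r$ in $\C^n$. A Hermitian metric $\beta$ is identified with its $(1,1)$-form, and
\[
 \Ric_\beta=-\ddc\log\det\beta,\qquad s_\beta=\tr_\beta\Ric_\beta,\qquad \Delta_\beta u=\tr_\beta\ddc u.
\]
For a positive function $\chi$,
\begin{equation}\label{eq:conformal}
 s_{\chi^{-2}\beta}=\chi^2s_\beta+2n\bigl(\chi\Delta_\beta\chi-|\partial\chi|_\beta^2\bigr).
\end{equation}

A \emph{closed disc} is a map $f\colon\Db\to M$ of H\"older class $C^{1/2}$ that is holomorphic on $\D$. Its center is $f(0)$. Let $e$ be a nowhere zero continuous section of $f^*\det TM$ on $\Db$ that is holomorphic on $\D$; one exists by Lemma~\ref{lem:tubes}. Put
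\begin{equation}\label{eq:P}
 P_\beta(f)=\log|e(0)|_\beta^2-\bigl\langle\log|e|_\beta^2\bigr\rangle .
\end{equation}
By the mean value property this does not depend on $e$. It uses $\beta$ only at $f(0)$ and along $f(\T)$.

We use three classical facts.
\begin{enumerate}
\item[(F1)] The Cauchy transform $\mathcal C\phi(z)=\pi^{-1}\int_\D\phi(\zeta)(z-\zeta)^{-1}dS$ satisfies $\partial_{\bar z}\mathcal C\phi=\phi$. It is bounded from $L^\infty(\D)$ to $W^{1,4}(\D)\subset C^{1/2}(\Db)$.
\item[(F2)] For a square matrix $A\in L^\infty(\D)$ there is a matrix $H\in W^{1,4}(\D)$, invertible on $\Db$, with $\partial_{\bar z}H=AH$. This follows from local solvability and the triviality of holomorphic bundles on $\C$; see \cite[Appendix~A]{QT1}.
\item[(F3)] For a positive definite Hermitian matrix $N\in C^{1/2}(\T)$ there is an invertible matrix $Q\in C^{1/2}(\Db)$, holomorphic on $\D$, with $Q^*NQ=I$ on $\T$ \cite{WM,CG}.
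\end{enumerate}

Take charts $\phi_i$ and a subordinate partition of unity $\chi_i$. The map
\[
 q\longmapsto\sum_i\chi_i(p)\,(d\phi_i)_p^{-1}\bigl(\phi_i(q)-\phi_i(p)\bigr)\in T_pM
\]
is holomorphic near $p$, with differential the identity at $p$. Its local inverse $\exp_p(v)$ is smooth in $(p,v)$ and holomorphic in $v$. Fix a complete Hermitian metric $h$ on $M$, so large that every $\exp_p$ is biholomorphic from $\{|v|_h<2\}$ onto its image. Let $d$ be the distance of $h$, normalized so that $|f'|_h\,|dz|$ is the length element along a disc.

A sequence of closed discs $g_j$ is \emph{confined} if there is a smooth map $k\colon\Db\to M$ with
\[
 g_j(z)\in\exp_{k(z)}\{|v|_h<1\}\qquad\text{for all $j$ and all }z\in\Db.
\]
A constant sequence $g$ is confined, with $k(z)=g(\varrho z)$ for $\varrho$ close to $1$.

\subsection{The uniform disc condition}
\begin{lemma}\label{lem:examples}
Condition $\mathrm{(U)}$ holds for taut manifolds, for Stein manifolds, and for compact Hermitian manifolds of nonpositive Chern holomorphic sectional curvature. A manifold satisfying $\mathrm{(U)}$ contains no rational curve.
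\end{lemma}
\begin{proof}
Let $M$ be taut, let $f$ satisfy the hypothesis of \eqref{eq:U}, and let $R-r\le|z|<R-1$. Take $z_1$ on a ray through $z$ with $|z_1|=R-1$. The Poincar\'e distance from $z$ to $z_1$ in $\{|z|<R\}$ is at most $\log r$. Choose a biholomorphism $\phi\colon\D\to\{|z|<R\}$ with $\phi(0)=z_1$, and write $z=\phi(w)$. Then $|w|\le\tanh\log r$ and $|\phi'(w)|\ge R-|z|\ge1$. The maps $f\circ\phi$ have centers in a fixed compact set, so they form a relatively compact family. Hence $f'(z)=(f\circ\phi)'(w)/\phi'(w)$ lies in a fixed compact set.

For a closed submanifold of $\C^N$, apply the maximum principle to $(f,f')$. In the third case, $|f'|^2$ is subharmonic because $(|f'|^2)_{z\bar z}=|\nabla f'|^2-R(f',\overline{f'},f',\overline{f'})\ge0$.

Finally, suppose that $\phi\colon\mathbb P^1\to M$ is holomorphic with $\phi'(0)\ne0$. The derivatives of $z\mapsto\phi(jz)$ are uniformly bounded on $1\le|z|<2$ and unbounded at $0$. This violates \eqref{eq:U} with $R=r=2$.
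\end{proof}

\section{Boundary collars and uniform variations}
\subsection{Discs with nearby boundaries}\label{sec:collar}
Fix a compact set $\Sigma\subset M$. Choose $a>0$ and $C_0\ge1$ with the following property, where $\Sigma_1=\{p:d(p,\Sigma)\le a\}$. If $p\in\Sigma_1$ and $d(p,q)\le a$, then $q\in\exp_p\{|v|_h<1\}$, and the chart $\ell_p=\exp_p^{-1}$ satisfies
\begin{equation}\label{eq:charts}
 C_0^{-1}d(p,q)\le|\ell_p(q)|\le C_0\,d(p,q),\qquad
 |\xi|_h\le C_0|d\ell_p(\xi)|\quad(\xi\in T_qM).
\end{equation}
Given a continuous loop $\gamma\colon\T\to\Sigma$, we say that a closed disc $g$ \emph{follows $\gamma$ to depth $y$} if
\[
 d\bigl(g(z),\gamma(z/|z|)\bigr)\le a/3\qquad(1-y\le|z|\le1).
\]

\begin{lemma}\label{lem:confined}
Suppose that the closed discs $g_j$ follow $\gamma$ to depth $y_0<1$ and converge locally uniformly on $\{|z|<1-y_0/3\}$ to a map $g$ into $M$. Then a tail of the sequence is confined.
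\end{lemma}
\begin{proof}
Choose a smooth map $\pi\colon\Db\to\Db$ that preserves each ray, is the identity on $|z|\le1-y_0$, and maps $1-y_0\le|z|\le1$ into $1-y_0\le|z|\le1-y_0/2$. Put $k=g\circ\pi$. On $|z|\le1-y_0$ we have $g_j\to k$ uniformly. Elsewhere both $g_j(z)$ and $k(z)$ are within $a/3$ of $\gamma(z/|z|)$.
\end{proof}

\begin{lemma}[Uniform collar]\label{lem:collar}
Suppose that $M$ satisfies $\mathrm{(U)}$. There is $\eps>0$, depending only on $\Sigma$, such that for every continuous $\gamma\colon\T\to\Sigma$, each sequence of closed discs with $d(g_j,\gamma)\le\eps$ on $\T$ has a confined subsequence.
\end{lemma}
\begin{proof}
Let $\eps<a/3$, to be fixed below. Choose $y_0\in(0,1/10]$ such that $d(\gamma(\zeta),\gamma(\zeta'))\le\eps$ whenever $|\zeta-\zeta'|\le4y_0$. Let $g$ be a closed disc with $d(g,\gamma)\le\eps$ on $\T$. By continuity there is a largest $y\in(0,y_0]$ such that $g$ follows $\gamma$ to depth $y$. We claim that $y=y_0$.

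Suppose that $y/3\le1-|z|\le2y/3$. Then $g$ maps the disc of radius $y/3$ about $z$ into the ball of radius $a$ about $\gamma(z/|z|)$. Cauchy's estimate and \eqref{eq:charts} give $(y/3)|g'(z)|_h\le C_0^2a$. Thus
\begin{equation}\label{eq:rescale}
 w\longmapsto g(yw/3),\qquad |w|<R:=3/y-1,
\end{equation}
satisfies the hypothesis of \eqref{eq:U} with $\mathcal K=\{\xi\in TM|_{\Sigma_1}:|\xi|_h\le C_0^2a\}$. Taking $r=5$, we obtain a constant $L$, independent of $\eps$, $\gamma$ and $g$, such that
\[
 |g'(z)|_h\le L/y\qquad(y\le1-|z|\le2y).
\]
Put $\theta=\min\{1,a/(3L)\}$. Integration along rays gives
\begin{equation}\label{eq:deeper}
 d\bigl(g(z),\gamma(z/|z|)\bigr)\le2a/3\qquad\bigl(1-|z|\le(1+\theta)y\bigr).
\end{equation}

Assume that $y<y_0$. By maximality there is a point $z_0=(1-y)\zeta_0$, with $\zeta_0\in\T$, such that $d(g(z_0),p)=a/3$ for $p=\gamma(\zeta_0)$. Consider the lens
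\[
 W=\{z\in\Db:|z-\zeta_0|\le(1+\theta)y\}.
\]
For $z\in W$ we have $|z/|z|-\zeta_0|\le4y$. By \eqref{eq:deeper} and the choice of $y_0$, the map $\ell_p\circ g$ is defined on $W$ and has norm at most $C_0a$. Its norm on $W\cap\T$ is at most $2C_0\eps$.

The harmonic measure of $W\cap\T$ at $z_0$ is at least a number $\nu>0$ depending only on $\theta$. Indeed, after dilation by $1/y$ the lenses vary continuously for $0\le y\le1/10$, with a half-disc as the limit at $y=0$. Since $\log|\ell_p\circ g|$ is subharmonic,
\[
 \frac{a}{3C_0}\le|\ell_p(g(z_0))|\le C_0a\,(2\eps/a)^\nu .
\]
Fix $\eps$ so small that this is false. Then $y=y_0$.

Now apply \eqref{eq:U} to \eqref{eq:rescale} with $y=y_0$ and $r=R$. It shows that $g'(z)$ lies in a compact set independent of $g$ for $|z|<1-y_0/3$. Ascoli's theorem and Lemma~\ref{lem:confined} complete the proof.
\end{proof}

The depth $y_0$ depends on the loop, but $\eps$ does not. This independence is used in Section~\ref{sec:disc}.

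\subsection{Tubes of uniform size}
A confined sequence need not converge on $\Db$. It nevertheless has holomorphic tubular neighborhoods of a fixed size. Given $k$, choose a smooth unitary frame of $k^*TM$ and regard $E(z,u)=\exp_{k(z)}u$ as a map $\Db\times B_2\to M$.

\begin{lemma}\label{lem:tubes}
Let $(g_j)$ be confined. After passing to a subsequence, there are $r_0,C>0$ and holomorphic maps $v\mapsto U_j(\cdot,v)$ from $B_{r_0}$ to $C^{1/2}(\Db,\C^n)$ with the following properties.
\begin{enumerate}
\item $|U_j|\le3/2$, and $\partial_vU_j(z,0)$ and its inverse have norm at most $C$.
\item $Y_j(z,v)=E(z,U_j(z,v))$ is holomorphic on $\D\times B_{r_0}$, and $Y_j(z,0)=g_j(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A map $z\mapsto E(z,u(z))$ is holomorphic exactly when
\[
 \partial_{\bar z}u=\Gamma(z,u),\qquad \Gamma=-(\partial_uE)^{-1}\partial_{\bar z}E.
\]
Here $\Gamma$ is smooth on $\Db\times B_2$ and holomorphic in $u$. Write $g_j=E(z,u_j)$ with $|u_j|<1$. The matrices $A_j=\partial_u\Gamma(z,u_j)$ are uniformly bounded, so we may assume that $A_j\to A$ weak-$*$ in $L^\infty$.

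Take $H$ from (F2) for $A$, and define operators on continuous matrix functions on $\Db$ by
\[
 L_jN=\mathcal C\bigl(H^{-1}(A_j-A)HN\bigr).
\]
By (F1), the images of the unit ball under all the $L_j$ lie in one compact set. Weak-$*$ convergence gives $L_jN\to0$ pointwise for each $N$, hence uniformly. Since the $L_j$ are uniformly bounded, they tend to zero uniformly on that compact set, so $\|L_j^2\|\to0$.

For large $j$, the operators $1-L_j$ therefore have uniformly bounded inverses, and $N_j=(1-L_j)^{-1}I$ tends to $I$ uniformly. The matrices $H_j=HN_j\in W^{1,4}$ satisfy $\partial_{\bar z}H_j=A_jH_j$. They and their inverses are uniformly bounded.

For $u=u_j+H_j\xi$ the equation becomes
\[
 \partial_{\bar z}\xi=\mathcal R_j(z,\xi):=H_j^{-1}\bigl\{\Gamma(z,u_j+H_j\xi)-\Gamma(z,u_j)-A_jH_j\xi\bigr\}.
\]
The right side is holomorphic in $\xi$ and is $O(|\xi|^2)$ on a fixed ball, uniformly in $j$ and $z$. The contraction principle in $C^0(\Db)$ solves $\xi=v+\mathcal C\mathcal R_j(\cdot,\xi)$ for $v$ in a ball $B_{r_0}$ independent of $j$. The solution is holomorphic in $v$ and equals $v+O(|v|^2)$ uniformly. By (F1) it is holomorphic with values in $W^{1,4}$. Put $U_j=u_j+H_j\xi$, so that $\partial_vU_j(z,0)=H_j(z)$, and decrease $r_0$ if necessary.
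\end{proof}

\section{The disc inequality}\label{sec:disc}
We prove a version of Theorem~\ref{thm:C} with a cutoff. For Theorem~\ref{thm:B} we also need it under the following hypothesis.
\begin{enumerate}
\item[$\mathrm{(Q)}$] $M$ is a closed submanifold of $\C^N\setminus F^{-1}(0)$ for some holomorphic map $F\colon\C^N\to\C^l$.
\end{enumerate}

\begin{proposition}\label{prop:disc}
Let the $n$-fold $M$ satisfy $\mathrm{(U)}$ or $\mathrm{(Q)}$. Let $\beta$ be a Hermitian metric and let $\chi\colon M\to[0,1]$ be smooth with compact support. Suppose that $\hat\beta=\chi^{-2}\beta$ satisfies $s_{\hat\beta}\ge-nb$ on $\Omega=\{\chi>0\}$ for a constant $b>0$. Fix $x\in\Omega$, and let $\mathcal A$ be the set of closed discs with center $x$ and boundary in $\Omega$. If $\eta$ is a Hermitian inner product on $T_xM$ with $|f'(0)|_\eta\le1$ for all $f\in\mathcal A$, then
\[
 P_{\hat\beta}(f)\le\Lambda+n\log b\quad(f\in\mathcal A),\qquad
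 \text{where }\ \Lambda=\log\frac{\hat\beta^n}{(n+1)^n\eta^n}(x).
\]
\end{proposition}

\subsection{The functional and its second variation}
By replacing $\eta$ with $\vartheta\eta$ and letting $\vartheta\uparrow1$ at the end, we may assume that $\sup_{\mathcal A}|f'(0)|_\eta<1$. Put
\[
 \psi(v)=-(n+1)\log(1-|v|_\eta^2),\qquad \Phi(g)=\psi(g'(0))+P_{\hat\beta}(g).
\]
Then $\psi\ge0$, and in $\eta$-unitary coordinates $\det(\psi_{j\bar k})=(n+1)^ne^\psi$.

Let $\Sigma$ be the support of $\chi$. Under $\mathrm{(U)}$, take $\eps$ from Lemma~\ref{lem:collar}; under $\mathrm{(Q)}$ it is chosen in \S\ref{sec:Q}. Fix a smooth function $\sigma\colon M\times M\to[0,1]$ that equals $1$ on the diagonal and vanishes where $d\ge\eps$. For a given $f\in\mathcal A$, put
\[
 \sigma_g(\zeta)=\sigma(f(\zeta),g(\zeta)),\qquad
 \mathcal U=\{g\in\mathcal A:\sigma_g>0\text{ on }\T\},\qquad
 S(g)=\langle\log\sigma_g\rangle .
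\]
Thus $S\le0$ on $\mathcal U$, and $S(f)=0$. For a family with parameter $t\in\C^n$, write $\Lv=\sum_k\partial_{t_k}\partial_{\bar t_k}|_{t=0}$.

\begin{lemma}\label{lem:variation}
Let $(g_j)$ be a confined sequence in $\mathcal U$. After passing to a subsequence, there are $r_1>0$ and families $g_{j,t}\in\mathcal U$, $t\in B_{r_1}$, holomorphic in $(z,t)$ and with values in one compact set, such that $g_{j,0}=g_j$ and the following hold.
\begin{enumerate}
\item The numbers $\Phi(g_j)$ are bounded above. The $t$-derivatives of orders $1$ to $3$ of $\Phi(g_{j,t})$ and $S(g_{j,t})$ are bounded uniformly in $j$ and $t$.
\item The fields $V_k=\partial_{t_k}g_{j,t}|_{t=0}$ satisfy $|V_k|_\beta\le1$ on $\T$.
\item For a constant $C_1$ independent of $f$ and of the sequence,
\[
 \Lv\Phi\ge n\exp\frac{\Phi(g_j)+2nS(g_j)-\Lambda}{n}-nb,\qquad \Lv S\ge-C_1 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
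Take the tubes $Y_j$ of Lemma~\ref{lem:tubes} and omit the index $j$. By Cauchy's estimates, after decreasing $r_0$, all $v$-derivatives of $U$ are uniformly bounded and $\det\partial_vU$ is uniformly bounded away from zero.

Let $N(\zeta)$ be the matrix of $\beta$ in the frame $\partial_vY(\zeta,0)$, and put $m(\zeta)=\sigma_g(\zeta)\chi(g(\zeta))$. By (F3) there is an invertible holomorphic matrix $Q\in C^{1/2}(\Db)$ with
\[
 Q^*NQ=m^2I\quad\text{on }\T.
\]
The matrices $N^{\pm1}$ are uniformly bounded. Hence $\|Q(\zeta)\|\le Cm(\zeta)$ on $\T$, and $\|Q\|\le C$ on $\Db$ by the maximum principle. For $t$ in a fixed ball, define the closed discs
\[
 g_t(z)=Y\bigl(z,zQ(z)t\bigr),\qquad g_t(0)=x .
\]
On $\T$ the fields $V_k$ are orthogonal, with $|V_k|_\beta=m$ and $|V_k|_{\hat\beta}=\sigma_g$. This proves (2).

The $t$-derivatives of orders $1$ to $3$ of $\chi(g_t(\zeta))$ and $\sigma_{g_t}(\zeta)$ are $O(m(\zeta))$, while $m\le\chi\circ g$ and $m\le\sigma_g$. On a smaller fixed ball $B_{r_1}$, both functions therefore retain at least half of their values at $t=0$, and their logarithms have uniformly bounded derivatives. In particular, $g_t\in\mathcal U$.

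To compute $P_{\hat\beta}(g_t)$, use the determinant of the frame $\partial_vY(z,zQ(z)t)$. Its value at $z=0$ is independent of $t$. Writing $Y_z=Y(z,\cdot)$, we get
\begin{equation}\label{eq:Pt}
 P_{\hat\beta}(g_t)=\log\det(Y_0^*\hat\beta)(0)
 -\bigl\langle\log\det(Y_\zeta^*\beta)(\zeta Q(\zeta)t)\bigr\rangle
 +2n\langle\log\chi\circ g_t\rangle .
\end{equation}
Also $g_t'(0)=g'(0)+Wt$, where $W=\partial_vY(0,0)Q(0)$ is uniformly bounded. These formulas prove (1).

Differentiating \eqref{eq:Pt} and the definition of $S$ gives
\[
 \Lv P_{\hat\beta}=\langle\sigma_g^2\,s_{\hat\beta}\circ g\rangle\ge-nb,\qquad
 \Lv S=\bigl\langle\chi^2(\sigma\Delta_\beta\sigma-|\partial\sigma|_\beta^2)\bigr\rangle\ge-C_1.
\]
In the second formula $\sigma$ is differentiated in its second argument and evaluated at $(f(\zeta),g(\zeta))\in\Sigma\times\Sigma$. Thus $C_1$ is independent of $f$ and $g$.

Finally, the determinant of the frame $\partial_vY(z,0)Q(z)$ has squared $\hat\beta$-norm $\sigma_g^{2n}$ on $\T$. By \eqref{eq:P}, in $\eta$-unitary coordinates,
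\[
 |\det W|^2\det\hat\beta(x)=\exp\bigl(P_{\hat\beta}(g)+2nS(g)\bigr).
\]
The arithmetic--geometric mean inequality now gives
\[
 \Lv\psi(g_t'(0))\ge n\bigl((n+1)^ne^{\psi(g'(0))}|\det W|^2\bigr)^{1/n}
 =n\exp\frac{\Phi(g)+2nS(g)-\Lambda}{n}.\qedhere
\]
\end{proof}

\subsection{Maximizing sequences}
Put $C_2=(C_1+2)/n$.

\begin{lemma}\label{lem:step}
For every $f\in\mathcal A$ and $\lambda>0$ there is $g\in\mathcal U$ with
\begin{equation}\label{eq:step}
 \Phi(g)+\lambda S(g)\ge\Phi(f)-\lambda^2,\qquad
 \Phi(g)+2nS(g)\le\Lambda+n\log(b+C_2\lambda).
\end{equation}
\end{lemma}
\begin{proof}[Proof under $\mathrm{(U)}$]
Choose $g_j\in\mathcal U$ along which $J=\Phi+\lambda S$ tends to its supremum on $\mathcal U$. By Lemma~\ref{lem:collar} with $\gamma=f|_\T$, we may assume that the sequence is confined. Lemma~\ref{lem:variation}(1) shows that the supremum is finite. It is at least $J(f)=\Phi(f)$, which gives the first inequality for large $j$.

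We have $J(g_{j,t})\le J(g_j)+o(1)$ uniformly on $B_{r_1}$. Averaging Taylor's formula over $|t|=r$ gives
\[
 \frac{r^2}{n}\Lv J\le o(1)+Cr^3,
\]
with $C$ independent of $j$. Letting $j\to\infty$ and then $r\to0$, we obtain $\limsup_j\Lv J\le0$. Thus $\Lv J\le2\lambda$ for large $j$, and Lemma~\ref{lem:variation}(3) gives the second inequality.
\end{proof}

\subsection{A barrier for the quasi-affine case}\label{sec:Q}
Assume $\mathrm{(Q)}$, and take $a$ and $\Sigma_1$ from \S\ref{sec:collar}. Since $M$ is embedded, we can choose $\eps'>0$ and then $\eps>0$ such that, for $p\in\Sigma$ and $q\in M$,
\[
 |p-q|\le2\eps'\ \Longrightarrow\ d(p,q)\le a/3,\qquad
 d(p,q)\le\eps\ \Longrightarrow\ |p-q|\le\eps'.
\]
All discs in $\mathcal A$ lie in a fixed ball of $\C^N$. Rescale $F$ so that $|F|\le1$ on that ball.

\begin{proof}[Proof of Lemma~\ref{lem:step} under $\mathrm{(Q)}$]
For $g\in\mathcal U$, the maximum principle gives $|g-f|\le\eps'$ on $\Db$. Hence there is $y_0<1$ such that every $g\in\mathcal U$ follows $f|_\T$ to depth $y_0$. On this collar $g$ takes values in $\Sigma_1$, where $|F|$ is bounded below.

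The Euclidean norm of the section $e$ in \eqref{eq:P} has subharmonic logarithm. Since $\hat\beta$ dominates a multiple of the Euclidean metric on $\Omega$, it follows that $P_{\hat\beta}$ is bounded above on $\mathcal A$. So $J=\Phi+\lambda S$ is bounded above on $\mathcal U$.

Choose $\rho\in C_c^\infty(\D)$ with $0\le\rho\le1$ and $\rho=1$ on $|z|\le1-y_0$. Put
\[
 \varphi_g=\log|F\circ g|^2,\qquad
 \Psi(g)=\int_\D\rho\,\varphi_g\,(\varphi_g)_{z\bar z}\,dS .
\]
Since $\varphi_g$ is nonpositive and subharmonic, the integrand is nonpositive.

\emph{Confinement.} Suppose that $g_j\in\mathcal U$ and that $\Psi(g_j)$ is bounded below. By Montel's theorem we may assume that $g_j\to g$ locally uniformly on $\D$, as maps to $\C^N$. Suppose that $F(g(z_0))=0$. Then $|z_0|<1-y_0$, and the zero is isolated. On a small disc about $z_0$, Green's formula shows that the integral of $(\varphi_{g_j})_{z\bar z}$ has a limit at least $\pi$. Therefore
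\[
 \limsup_j\Psi(g_j)\le\pi\sup_{|z-z_0|\le r}\log|F(g(z))|^2
\]
for all small $r$. The right side tends to $-\infty$ as $r\to0$, a contradiction. Thus $g$ maps into $M$, and Lemma~\ref{lem:confined} gives a confined subsequence.

\emph{Second variation.} Take a family from Lemma~\ref{lem:variation}, let $t$ be one of the parameters $t_k$, and put $\varphi(z,t)=\log|F(g_t(z))|^2$. Integration by parts gives
\begin{align*}
 \partial_t\partial_{\bar t}\Psi
 ={}&2\int_\D\rho\,\bigl(\varphi_{z\bar z}\varphi_{t\bar t}-|\varphi_{z\bar t}|^2\bigr)\,dS\\
 &+\int_\D\Bigl\{\bigl(\rho_{z\bar z}\varphi+2\Rea(\rho_{\bar z}\varphi_z)\bigr)\varphi_{t\bar t}
 -2\Rea(\rho_{\bar z}\varphi_t\varphi_{z\bar t})\Bigr\}\,dS .
\end{align*}
The first integral is nonnegative because $\varphi$ is plurisubharmonic. The second is taken over a fixed compact part of the collar. At $t=0$ its integrand depends only on $g$, $V_k$ and their first $z$-derivatives. These are bounded there by Lemma~\ref{lem:variation}(2), the maximum principle in $\C^N$, and Cauchy's estimate. Hence $\Lv\Psi\ge-C_3$, where $C_3$ depends on $f$ but not on the sequence.

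The derivatives of $\Psi(g_{j,t})$ are also bounded uniformly in $j$, after decreasing $r_1$, because these holomorphic families lie in one compact subset of $M$.

\emph{Conclusion.} Choose $\delta>0$ with $\delta|\Psi(f)|<\lambda^2$ and $\delta C_3\le\lambda$. Take a maximizing sequence for $J+\delta\Psi$ on $\mathcal U$. Since $J$ is bounded above, $\Psi(g_j)$ is bounded below, so we may assume that the sequence is confined. For large $j$,
\[
 J(g_j)\ge J(g_j)+\delta\Psi(g_j)\ge\Phi(f)-\lambda^2 .
\]
The Taylor argument used under $\mathrm{(U)}$ gives $\limsup_j\Lv(J+\delta\Psi)\le0$. Thus $\Lv J\le2\lambda$ for large $j$, and Lemma~\ref{lem:variation}(3) applies again.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Proposition~\ref{prop:disc}]
First take $\lambda=2n$ in \eqref{eq:step}. The two left sides then coincide, so
\[
 \Phi(f)\le4n^2+\Lambda+n\log(b+2nC_2)\qquad(f\in\mathcal A).
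\]
Hence $\Phi^*=\sup_{\mathcal A}\Phi$ is finite. Now let $\lambda>0$ be arbitrary, and choose $f$ with $\Phi(f)\ge\Phi^*-\lambda^2$. Since $S(g)\le0$ and $\Phi(g)\le\Phi^*$, the first inequality in \eqref{eq:step} gives
\[
 \Phi(g)\ge\Phi^*-2\lambda^2,\qquad S(g)\ge-2\lambda .
\]
The second then gives $\Phi^*\le\Lambda+n\log(b+C_2\lambda)+2\lambda^2+4n\lambda$. Let $\lambda\to0$ and use $\psi\ge0$.
\end{proof}

From now on, fix a smooth function $\chi_0\colon\mathbb R\to[0,1]$ that is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $\chi=\chi_0(\tau/R)$. By \eqref{eq:conformal}, $s_{\hat\beta}\ge-n-O(1/R)$. For a given disc $f$ and large $R$, we have $\chi=1$ on $f(\Db)$. Apply Proposition~\ref{prop:disc} and let $R\to\infty$. The constant disc gives the volume bound.
\end{proof}

\section{Bigness and completion of Theorems~\ref{thm:A} and~\ref{thm:B}}
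Let $X$ be compact and put $M=X\setminus D$. If $n=1$ and $\deg(K_X+D)\le0$, then $M$ is $\mathbb P^1$, $\C$, $\C^*$ or an elliptic curve, and it has no hyperbolic point. We may therefore assume that $n\ge2$.

\subsection{A bigness criterion at one point}
Fix a Hermitian metric $\omega$ on $X$ and a smooth metric on $\mathcal O(D)$ with $|s_D|\le1$. Put $\tau=-\log|s_D|^2$, with $\tau=0$ if $D=0$. The form $\ddc\tau$ extends smoothly to $X$, and $\alpha=-\Ric_\omega+\ddc\tau$ represents $2\pi c_1(K_X+D)$.

Call a Hermitian metric $\beta$ on $M$ \emph{admissible} if $s_\beta\ge-n$, if $\beta$ dominates a positive multiple of $\omega$, and if $|\partial\tau|_\beta$ is bounded. Then $\Delta_\beta\tau$ is bounded too.

\begin{proposition}\label{prop:big}
Let $B$ be a ball centered at $x$, relatively compact in a coordinate chart of $M$. Suppose that there is a constant $C$ with
\begin{equation}\label{eq:hyp}
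 P_\beta(f)\le\log\frac{\beta^n}{\omega^n}(x)+C
\end{equation}
for all admissible $\beta$ and all linear discs $f(z)=zq$, $q\in B$. Then $K_X+D$ is big.
\end{proposition}
\begin{proof}
Let $dV$ be Lebesgue measure on $B$, and let $\av_B$ denote the mean over $B$. To a real $(n-1,n-1)$-form $\Theta$ associate the Hermitian matrix $\hat\Theta$ on $B$ defined by $\xi\wedge\Theta=\tr(\xi\hat\Theta)\,dV$ for $(1,1)$-forms $\xi$. For smooth $\Theta>0$ on $X$, put
\[
 p(\Theta)=\exp\Bigl(\frac1n\av_B\log\det\hat\Theta\Bigr).
\]
This is the infimum of $\frac1n\av_B\tr(\xi\hat\Theta)$ over all $\xi>0$ with $\av_B\log\det\xi=0$. Hence $p$ is concave and homogeneous of degree one.

\emph{Step 1: an admissible metric.}
Let $\Theta>0$ satisfy $\partial\bar\partial\Theta=0$. Write $\Theta=G^{n-1}$ for a Hermitian metric $G$ on $X$ \cite{Michelsohn}. Choose any number $A>\max\{0,\int_X\alpha\wedge\Theta\}$, and define $c>0$ by $A=\int_X\alpha\wedge\Theta+c\int_XG^n$. There is a smooth function $u$ on $X$ with
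\begin{equation}\label{eq:semilinear}
 \tr_G(\alpha+\ddc u)+nc=n\kappa,\qquad \kappa=(e^u\omega^n/G^n)^{1/n}.
\end{equation}
Indeed, since $G$ is Gauduchon, the range of $\Delta_G$ consists of the functions of zero $G^n$-integral. So some $u_0$ makes the left side a positive constant. Subtracting and adding a large constant to $u_0$ gives an ordered subsolution and supersolution, and monotone iteration gives $u$. Integrating \eqref{eq:semilinear} yields
\begin{equation}\label{eq:mass}
 \int_X\kappa\,G^n=A .
\end{equation}

On $M$, for $\delta>0$, put
\[
 G_\delta=G+\delta\,i\partial\tau\wedge\bar\partial\tau,\qquad
 w_\delta=\bigl(e^{-\tau}+\delta e^{-\tau}|\partial\tau|_G^2\bigr)^{1/n},\qquad
 \beta=\kappa w_\delta^{-1}G_\delta .
\]
Then $\beta^n=e^{u+\tau}\omega^n$, so $\Ric_\beta=-(\alpha+\ddc u)$ and
\[
 -s_\beta=\kappa^{-1}w_\delta\tr_{G_\delta}(\alpha+\ddc u).
\]
The function $e^{-\tau}|\partial\tau|_G^2=|\nabla s_D|_G^2$ is bounded. Thus, as $\delta\to0$, $w_\delta$ tends uniformly to $e^{-\tau/n}$, which vanishes along $D$. The traces $\tr_{G_\delta}(\alpha+\ddc u)$ are uniformly bounded and converge locally uniformly on $M$. It follows that $-s_\beta$ tends uniformly to $ne^{-\tau/n}(1-c/\kappa)$, whose supremum is less than $n$.

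Fix $\delta$ so small that $s_\beta\ge-n$. The metric $\beta$ dominates a positive multiple of $G_\delta$, so it is admissible.

\emph{Step 2: a degree bound.}
In the coordinates of $B$, a linear disc has
\[
 P_\beta(f)=\log\det\beta(x)-\langle\log\det\beta(\zeta q)\rangle .
\]
The term $\log\det\beta(x)$ cancels in \eqref{eq:hyp}. Averaging over $q\in B$ and using $\beta^n=e^{u+\tau}\omega^n$, we obtain $\av_Bu\ge-C'$, with $C'$ independent of $\Theta$ and $A$.

Now $\det\hat\Theta$ is a constant multiple of $(\det G)^{n-1}$. By \eqref{eq:mass} and Jensen's inequality,
\[
 A\ge\int_B\kappa\,G^n\ge c'\av_B\bigl(e^{u/n}(\det\hat\Theta)^{1/n}\bigr)\ge c_0\,p(\Theta),
\]
where $c',c_0>0$ are independent of $\Theta$ and $A$. Since $A$ was arbitrary and $p(\Theta)>0$,
\begin{equation}\label{eq:degree}
 \int_X\alpha\wedge\Theta\ge c_0\,p(\Theta)\qquad(\Theta>0,\ \partial\bar\partial\Theta=0).
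\end{equation}

\emph{Step 3: a positive current.}
Consider pairs $(\Theta,t)$ consisting of a smooth real $(n-1,n-1)$-form and a real number. By \eqref{eq:degree}, the open convex cone $\{\Theta>0,\ t<c_0p(\Theta)\}$ is disjoint from the subspace $\{\partial\bar\partial\Theta=0,\ t=\int\alpha\wedge\Theta\}$. The Hahn--Banach theorem gives a continuous functional $T(\Theta)-\mu t$ that is positive on the cone and zero on the subspace.

Letting $t\to-\infty$ shows that $\mu\ge0$. Testing on $G^{n-1}$ for a Gauduchon metric $G$, which exists by \cite{Gauduchon}, shows that $\mu\ne0$. Normalize $\mu=1$. Then
\begin{equation}\label{eq:T}
 T(\Theta)\ge c_0\,p(\Theta)\qquad\text{for all smooth }\Theta>0,
\end{equation}
so $T$ is a positive current. The difference $T-\alpha$ annihilates all $\partial\bar\partial$-closed forms. By the duality of Bott--Chern and Aeppli cohomology it is $\ddc$-exact. Thus $T$ is the curvature current of a singular metric on $K_X+D$.

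Let $T_{\rm ac}$ be the absolutely continuous part of $T$, and suppose that $\det T_{\rm ac}=0$ almost everywhere on $B$. Choose a Borel set $B'\subset B$ of full measure that carries no singular mass of $T$, and a Borel field of unit vectors $v\in\ker T_{\rm ac}$ on $B'$. For $0<\epsilon<1$, define a Borel form $\Theta$ by
\[
 \hat\Theta=\epsilon I+(\epsilon^{1-n}-\epsilon)vv^*\ \text{ on }B',\qquad
 \Theta=\epsilon\,\omega^{n-1}\ \text{ elsewhere}.
\]
Then $p(\Theta)=1$ and $\int_XT\wedge\Theta=O(\epsilon)$. Approximate $\Theta$ by smooth forms with uniform positive upper and lower bounds, in $L^1$ of the sum of the volume measure and the trace measure of $T$. Inequality \eqref{eq:T} passes to the limit and gives $c_0\le O(\epsilon)$, a contradiction.

Hence $\int_XT_{\rm ac}^n>0$. By Popovici's theorem \cite[Theorem~1.3]{Popovici}, a line bundle on a compact complex manifold is big if it has a positive curvature current with this property.
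\end{proof}

\subsection{Canonical ampleness}\label{sec:A}
\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:1}]
Let $x$ be a hyperbolic point of $M$. A small multiple of $\omega_x$ can serve as $\eta$ in Theorem~\ref{thm:C}, which then gives \eqref{eq:hyp} for every admissible metric. By Proposition~\ref{prop:big}, $K_X+D$ is big, so $X$ is Moishezon.

Suppose that $D=0$. Then $X$ has no rational curve by Lemma~\ref{lem:examples}. A Moishezon manifold without rational curves is projective \cite[Corollary~1.4.6]{BCHM}. A projective manifold of general type without rational curves has ample canonical bundle \cite[Lemma~2.1]{DT}.

The corollary follows from Lemma~\ref{lem:examples}, since every point of a taut manifold is hyperbolic. Complete hyperbolic manifolds and hyperbolically embedded complements of divisors are taut; see \cite[Chapters~3 and~5]{Kobayashi}.
\end{proof}

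\subsection{The affine cone}\label{sec:B}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Embed $X$ in $\mathbb P^N$. Let $\pi\colon\widetilde M\to M$ be the part of the punctured affine cone in $\C^{N+1}$ that lies over $M$. It has dimension $n+1$. It satisfies $\mathrm{(Q)}$, with $F$ a tuple of homogeneous polynomials of positive degree that define $D$ in $\mathbb P^N$. Put $\varsigma=\log|Z|^2$, and choose $\omega$ with $\pi^*\omega=\ddc\varsigma$.

Suppose that $M$ is hyperbolic near $x$. Choose a unit vector $\tilde x$ over $x$, and let $\ell(Z)=\sum_jZ_j\overline{\tilde x_j}$. Take a neighborhood $O$ of $x$, over which $\ell\ne0$, and a constant $C_4$ with $|f'(0)|_\omega\le C_4$ for all discs in $M$ centered in $O$. Then $|f'(z)|_\omega\le C_4/(1-|z|)$ whenever $f(z)\in O$. So there is $r>0$ such that every disc centered at $x$ maps $\{|z|<r\}$ into $O$.

Let $g$ be a closed disc in $\widetilde M$ with center $\tilde x$ and $\varsigma\circ g\le R$ on $\T$. Then $\varsigma\circ g\le R$ on $\Db$. The function $\phi=\log(\ell\circ g)$ is holomorphic on $|z|<r$, with $\phi(0)=0$ and $2\Rea\phi\le R$. The Borel--Carath\'eodory inequality gives
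\[
 |\partial\varsigma(g'(0))|=|\phi'(0)|\le R/r .
\]
Thus $|g'(0)|_{\eta_R}\le1$ for
\[
 \eta_R=(C_4^2+r^{-2})^{-1}\bigl(\pi^*\omega+R^{-2}i\partial\varsigma\wedge\bar\partial\varsigma\bigr).
\]

Given an admissible metric $\beta$ on $M$, put
\[
 \beta_R=\pi^*\beta+R^{-2}i\partial\varsigma\wedge\bar\partial\varsigma,\qquad
 \chi=\chi_0(\varsigma/R)\,\chi_0(\tau\circ\pi/R).
\]
The function $\chi$ has compact support in $\widetilde M$. In a local trivialization with fiber coordinate $w\in\C^*$, we have $\det\beta_R=R^{-2}|w|^{-2}\det\beta$. A unitary coframe of $\beta$, together with $\partial\varsigma/R$, is a unitary coframe of $\beta_R$. Consequently
\[
 s_{\beta_R}=s_\beta\circ\pi,\qquad |\partial\varsigma|_{\beta_R}=R,\qquad
 \Delta_{\beta_R}\varsigma=(\tr_\beta\omega)\circ\pi .
\]
By admissibility, $\Delta_{\beta_R}\varsigma$, $|\partial(\tau\circ\pi)|_{\beta_R}$ and $\Delta_{\beta_R}(\tau\circ\pi)$ are bounded independently of $R$. Once $R$ is large in terms of $\beta$, formula \eqref{eq:conformal} therefore gives $s_{\chi^{-2}\beta_R}\ge-(n+1)b$, where $b$ depends only on $n$ and $\chi_0$.

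Choose the ball $B$ so that $\pi$ has a holomorphic section through $\tilde x$ near $\overline B$. A linear disc $f$ in $B$ then lifts to a disc $\tilde f$ centered at $\tilde x$. The determinant formula gives $P_{\beta_R}(\tilde f)=P_\beta(f)$, and $\chi=1$ along $\tilde f$ for large $R$. Proposition~\ref{prop:disc}, in dimension $n+1$, yields
\[
 P_\beta(f)\le\log\frac{\beta_R^{n+1}}{\eta_R^{n+1}}(\tilde x)+(n+1)\log\frac{b}{n+2}
 =\log\frac{\beta^n}{\omega^n}(x)+C .
\]
The factors $R^{-2}$ cancel, so $C$ is independent of $R$ and $\beta$.This is \eqref{eq:hyp}, and Proposition~\ref{prop:big} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2}]
Let $M=X\setminus D$ be a resolution of the subvariety, with $X$ projective and $D$ a simple normal crossings divisor. Holomorphic maps decrease the Kobayashi pseudodistance. Hence the pseudodistance $d_M$ separates the points of any open subset of $M$ that maps injectively into $Y\setminus Z$.

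Take concentric coordinate balls $B'\Subset B''$, relatively compact in such a subset. By continuity, $d_M(\overline{B'},\partial B'')>0$. So there is $r>0$ such that every disc centered in $B'$ maps $\{|z|<r\}$ into $B''$. By Cauchy's estimate, $M$ is hyperbolic near the center of $B'$, and Theorem~\ref{thm:B} applies.
\end{proof}

\end{document}
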